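\documentclass{article}

\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\newcommand{\ex}[1]{\mathbb{E}[#1]}
\renewcommand{\Pr}[1]{\textup{\textbf{Pr}}\left[#1\right]}
\newcommand{\ind}[1]{\mathbf{1}[#1]}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\title{On Reed's list coloring problem for bounded color degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reed conjectured in 1999 that a graph can be colored from lists of size $d+1$ whenever each color in the list of a vertex appears in the lists of at most $d$ of its neighbors. Bohman and Holzman (2002) showed that $d+2$ colors may be needed, and Reed and Sudakov (2002) proved that $d+o(d)$ suffice. We prove that $d+(\log d)^{O(1)}$ colors suffice, even for correspondence coloring. More generally, consider a multipartite graph of maximum degree at most $d$ in which each vertex has at most $\mu$ neighbors in any one part. We show that it has an independent transversal if the parts have size at least $d+\mu(\log d)^{O(1)}$. This determines the second-order term in a theorem of Loh and Sudakov (2007) up to a polylogarithmic factor.
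\end{abstract}

\section{Introduction}

A graph can be colored greedily from any lists that are longer than its maximum degree. \emph{How much of this remains true if we only count the neighbors that compete for the same color?}

Let $L$ be a list assignment for a graph $G$. We say that $L$ has \emph{color degree} at most $d$ if for every vertex $v$ and every color $\alpha\in L(v)$, at most $d$ neighbors of $v$ have $\alpha$ in their lists. The clique $K_{d+1}$ with identical lists shows that lists of size $d$ do not guarantee a coloring. Reed~\cite{Ree99} proved that lists of size $2ed$ do, and suggested that the clique is the worst case.

\begin{conj}[Reed~\cite{Ree99}]\label{conj:reed}
If a list assignment $L$ for a graph $G$ has color degree at most $d$ and all lists have size at least $d+1$, then $G$ is $L$-colorable.
\end{conj}

\noindent Bohman and Holzman~\cite{BH02} found a counterexample for every $d\ge 2$. Their examples miss the conjectured bound by a single color, and the problem of finding the correct list size has been open since then. Haxell~\cite{Hax01} reduced the upper bound to $2d$, and Reed and Sudakov found the leading term.

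\begin{theorem}[Reed and Sudakov~\cite{RS02}]\label{thm:rs}
The conclusion of Conjecture~\ref{conj:reed} holds for lists of size $d+o(d)$.
\end{theorem}

These results are best viewed as statements about independent transversals. A \emph{cover} is a finite graph $H$ with a partition of $V(H)$ into independent sets. We call the vertices of $H$ \emph{colors} and the parts \emph{lists}. An \emph{independent transversal} is an independent set with exactly one color from each list. The cover has \emph{local degree} at most $\mu$ if no color has more than $\mu$ neighbors in one list.

A list assignment of color degree at most $d$ gives a cover of maximum degree at most $d$ and local degree at most one. Its colors are the pairs $(v,\alpha)$ with $\alpha\in L(v)$, and $(u,\alpha)$ is adjacent to $(v,\alpha)$ when $uv\in E(G)$. General covers of local degree at most one are the correspondence assignments of Dvo\v{r}\'ak and Postle~\cite{DP18}. The two upper bounds above take the following form for covers.

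\begin{theorem}[Haxell~\cite{Hax01}]\label{thm:haxell}
For $d\ge1$, every cover of maximum degree at most $d$ with lists of size at least $2d$ has an independent transversal.
\end{theorem}

\begin{theorem}[Loh and Sudakov~\cite{LS07}]\label{thm:ls}
For every $\gamma>0$ there exists $\delta>0$ such that every cover of maximum degree at most $d$ and local degree at most $\delta d$ with lists of size at least $(1+\gamma)d$ has an independent transversal.
\end{theorem}

Theorem~\ref{thm:ls} was extended to average degrees by Glock and Sudakov~\cite{GS22} and by Kang and Kelly~\cite{KK22}. Recently, Zhang~\cite{Zha26} showed that for correspondence assignments, lists of size $d+o(d)$ can even be partitioned into colorings. In all these statements the error term is $o(d)$. The proofs of Theorems~\ref{thm:rs} and~\ref{thm:ls} use the semi-random method, in which the list sizes fluctuate by about $\sqrt d$, and we are not aware of any earlier bound with an error term below this order. Our main result gives a polylogarithmic one.

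\begin{theorem}\label{thm:main}
There exists $d_0$ such that the following holds for all integers $d\ge d_0$ and $\mu\ge 1$. Every cover of maximum degree at most $d$ and local degree at most $\mu$ with lists of size at least $d+\mu(\log d)^{300}$ has an independent transversal.
\end{theorem}

In particular, for large $d$ the conclusion of Conjecture~\ref{conj:reed} holds for lists of size at least $d+(\log d)^{300}$, and the same is true for correspondence coloring. Likewise, any family of at least $d+(\log d)^{300}$ graphs of maximum degree at most $d$ on a common vertex set has a cooperative coloring in the sense of~\cite{AHHS15}.

The term $\mu$ is needed. Suppose that $d/\mu\ge 2$ is an integer. Take the cover of Bohman and Holzman for color degree $d/\mu$ and replace each color by $\mu$ non-adjacent copies. The result has maximum degree at most $d$, local degree $\mu$, lists of size $d+\mu$, and no independent transversal. Thus Theorem~\ref{thm:main} determines the second-order term in Theorem~\ref{thm:ls} up to a power of $\log d$. We have not optimized the exponent. Our argument does not remove the logarithms, and so the following question remains open.

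\begin{question}\label{q:const}
Is there a constant $C$ such that the conclusion of Conjecture~\ref{conj:reed} holds for lists of size $d+C$? Can one take $C=2$?
\end{question}

\noindent Corollary~\ref{cor:cliques} below shows that $d+2$ suffices for covers that are close to disjoint unions of cliques.

We now outline the proof. It builds on the approach of Dvo\v{r}\'ak, Kang, and Mik\v{s}an\'ik~\cite{DKM26} to the Borodin-Kostochka Conjecture for correspondence coloring. They split the graph into sparse vertices and near-cliques, and they sample a conflict-free coloring of a thinned instance as a whole, rather than one vertex at a time. Resampling then gives probability bounds that hold whatever happens far away, which is what the lopsided Lov\'asz Local Lemma requires. This way of using the local lemma goes back to Bernshteyn~\cite{Ber19}; see also~\cite{DJKP20} for the use of the hard-core model in coloring.

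We apply the sparse-dense decomposition to the cover rather than to the graph. If the cover is a disjoint union of cliques, then Hall's theorem gives an independent transversal with no loss at all. To deal with edges between the cliques, we sample a set of colors spanning none of these edges from the hard-core model. We then apply the lopsided local lemma with one bad event for each possible violation of Hall's condition. Such a violation may involve arbitrarily many lists, but there are few violations with a given boundary weight. We count them by an encoding in the spirit of Sapozhenko~\cite{Sap87}. Hall's condition in sampled regular bipartite graphs was studied through cut counting by Goel, Kapralov, and Khanna~\cite{GKK10}.

The lists that are to receive sparse colors are handled first, by a semi-random procedure similar to the one in~\cite{RS02}. The difficulty is that a single sparse color may block almost all of a near-clique. We compensate for this by moving weight to the remaining colors of the near-clique, in a way that almost preserves the expected weight of every color. Near-cliques with more than $d+1$ colors are treated by pairing non-adjacent colors, as in Reed~\cite{Ree98}. We also use equalizing coin flips, see~\cite{MR02}.

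Section~\ref{sec:prelim} collects notation and probabilistic tools. Section~\ref{sec:hall} treats covers that are close to disjoint unions of cliques, and Section~\ref{sec:decomp} gives the decomposition. In Section~\ref{sec:prob} we reduce the general case to the one from Section~\ref{sec:hall}.

\section{Definitions and Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $[n]=\{1,\ldots,n\}$, and $\ind{A}$ denotes the indicator of an event $A$. The set of neighbors of a vertex $v$ is $N(v)$. For a set $O$ of vertices, $N[O]$ consists of $O$ and all neighbors of its vertices. If $w$ assigns a number $w_v$ to each vertex, then $w(O)=\sum_{v\in O}w_v$.

Logarithms are natural. Throughout, $d$ is sufficiently large and
$$\ell=\log d.$$
All constants in the asymptotic notation are absolute.

\subsection{Probabilistic tools}

We need the general form of the lopsided local lemma~\cite{ES91}, see also~\cite{MR02}.

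\begin{theorem}[Lov\'asz Local Lemma]\label{thm:lll}
Let $\EE$ be a finite set of events. For each $A\in\EE$, let $x_A\in[0,1)$ and let $\EE_A\subseteq\EE$ be a set containing $A$. Suppose that for all $A\in\EE$ and $\EE'\subseteq\EE\setminus\EE_A$,
$$\Pr{A\Bigm|\bigwedge_{B\in\EE'}\lnot B}\le x_A\prod_{B\in\EE_A}(1-x_B)$$
whenever the condition has positive probability. Then with positive probability no event of $\EE$ occurs. In particular, this is the case if for some $D$ all sets $\EE_A$ have size at most $D$ and all these conditional probabilities are at most $\frac1{4D}$.
\end{theorem}

We use three concentration results. The first follows from Markov's inequality applied to $\exp(\sum_iX_i/\omega)$, since $e^x\le 1+2x$ for $x\in[0,1]$.

\begin{lemma}\label{lem:upper}
Let $X_1,\ldots,X_n\in[0,\omega]$ be random variables revealed in this order by a random process. Suppose that the expectation of $X_i$ given the preceding steps is always at most a constant $a_i$. Then $\Pr{\sum_iX_i>2\sum_ia_i+\omega t}\le e^{-t}$ for every $t>0$.
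\end{lemma}

\begin{lemma}\label{lem:bernstein}
Let $X$ be a function of independent random variables $Z_1,\ldots,Z_n$. Suppose that changing the value of $Z_i$ from $z$ to $z'$ changes $X$ by at most $\omega_i(z)+\omega_i(z')$, where $\omega_i$ takes values in $[0,\omega]$. If $M\ge\sum_i\ex{\omega_i(Z_i)}$, $0<\theta\le1$, and $t>0$, then
$$\Pr{|X-\ex X|>\theta M+6\omega t/\theta}\le 2e^{-t}.$$
In particular, this holds with $M\ge\ex X$ if $X$ is a sum of independent variables with values in $[0,\omega]$.
\end{lemma}
\begin{proof}
The $i$-th increment of the Doob martingale of $X$ has absolute value at most $2\omega$ and conditional variance at most $2\omega\ex{\omega_i(Z_i)}$. By Freedman's inequality~\cite{Fre75}, a deviation larger than $a$ has probability at most $2\exp\bigl(-\frac{a^2}{4\omega(M+a/3)}\bigr)$. For $a=\theta M+6\omega t/\theta$ we have $M+a/3\le\frac{4a}{3\theta}$, and the bound follows.
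\end{proof}

\begin{theorem}[Boucheron, Bousquet, Lugosi, and Massart~{\cite[Theorem 2]{BBLM05}}]\label{thm:moment}
Let $X$ be a function of independent random variables $Z_1,\ldots,Z_n$. Let $X^{(i)}$ be obtained by replacing $Z_i$ with an independent copy, and let $V=\sum_i\ex{(X-X^{(i)})^2\mid Z_1,\ldots,Z_n}$. Then for every $q\ge2$,
$$\|X-\ex X\|_q\le 4\sqrt{q\,\|V\|_{q/2}}.$$
\end{theorem}

Let $F$ be a graph with a \emph{fugacity} $\varphi_v>0$ at each vertex. The \emph{hard-core model} chooses an independent set $I$ of $F$ with probability proportional to $\prod_{v\in I}\varphi_v$. The next lemma is our version of the resampling argument of~\cite{DKM26}.

\begin{lemma}\label{lem:hardcore}
Suppose that $\varphi_v\le1$ and $\varphi(N(v))\le\frac12$ for every $v\in V(F)$. Let $O\subseteq V(F)$, and let $\GG$ be an event of positive probability determined by $I\setminus N[O]$.
\begin{itemize}
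\item[(a)] We have $\Pr{I\cap O=\emptyset\mid\GG}\le e^{-\varphi(O)/4}$.
\item[(b)] If $a_v\in[0,\omega]$ for $v\in O$ and $t>0$, then $\Pr{a(I\cap O)>2\sum_{v\in O}\varphi_va_v+\omega t\mid\GG}\le e^{-t}$.
\end{itemize}
\end{lemma}
\begin{proof}
Given $I\setminus\{v\}$, the vertex $v$ belongs to $I$ with probability $\varphi_v/(1+\varphi_v)$ if it has no neighbor in $I$, and with probability zero otherwise. Reveal the vertices of $O$ one by one. Each $v\in O$ is in $I$ with conditional probability at most $\varphi_v$, and so (b) follows from Lemma~\ref{lem:upper}.

For (a), consider $v\in O$, and condition on $\GG$ and on the absence of all earlier vertices of $O$ from $I$. A neighbor $u$ of $v$ is either known to be absent or not involved in the condition. Hence $u\in I$ with conditional probability at most $\varphi_u$. Thus $v$ has no neighbor in $I$ with conditional probability at least $\frac12$, and $v\in I$ with conditional probability at least $\varphi_v/4$. Multiplying over $v\in O$ gives (a).
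\end{proof}

\section{Nearly disjoint cliques}\label{sec:hall}

Suppose that some colors of a cover are divided into disjoint sets called \emph{blocks}. For a color $c$ in a block, let $K(c)$ be this block and let $N^+(c)=N(c)\setminus K(c)$. In this section we show that a fractional matching of lists to blocks can be rounded to an independent transversal, provided that it has a tiny surplus and the sets $N^+(c)$ are light.

\begin{theorem}\label{thm:hall}
Let $H$ be a cover of maximum degree at most $d$ whose colors are partitioned into blocks, where all lists and blocks have size at most $2d$. Let $0<\rho\le\ell^{-3}$, and let $w$ assign positive weights to the colors. Suppose that every list $P$, block $K$, and color $c$ satisfy
$$w(P)\ge1+\rho,\qquad w(K)\le1,\qquad w(P\cap K)\le\rho,\qquad w(N^+(c))\le\ell^{-4}.$$
Then $H$ has an independent transversal.
\end{theorem}
\begin{proof}
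By decreasing the weights, we can assume that $w(P)=1+\rho$ for every list $P$. Each color has weight at most $\rho$, and so $\rho\ge\frac1{2d}$.

Let $\Gamma$ be the bipartite graph whose vertices are the lists and the blocks, with an edge $PK$ of weight $w(P\cap K)$ whenever $P\cap K\ne\emptyset$. Its maximum degree is at most $2d$. For a vertex $v$ and a set $X$ of vertices of $\Gamma$, let $w(v,X)$ be the total weight of the edges from $v$ to $X$.

Let $A$ be a set of lists and $B$ a set of blocks. We say that $X=A\cup B$ is an \emph{obstacle} if $|B|=|A|-1$ and $\Gamma[X]$ is connected. Let $O(X)$ be the set of colors that belong to a list of $A$ but to no block of $B$, and let $m(X)=w(O(X))$. Then
\begin{equation}\label{eq:boundary}
m(X)=(1+\rho)|A|-\sum_{K\in B}w(K,A)=1+\rho|A|+\sum_{K\in B}\bigl(1-w(K,A)\bigr),
\end{equation}
and all terms on the right are non-negative.

\begin{claim}\label{cl:count}
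For every $m\ge1$, each list $P$ belongs to at most $e^{O(m\ell^2)}$ obstacles $X$ with $m(X)\le m$.
\end{claim}
\begin{proof}[Proof of claim]
Let $X$ be such an obstacle. By (\ref{eq:boundary}), we have $|X|\le 2m/\rho\le4md$, and the edges of $\Gamma$ leaving $X$ have total weight at most $2m$. Call a vertex $v$ of $\Gamma$ \emph{ambiguous} if either $v\in X$ and $w(v,X)<\frac34$, or $v\notin X$ and $w(v,X)>\frac14$. An ambiguous list in $X$ contributes more than $\frac14$ to $w(O(X))$. An ambiguous block in $X$ contributes more than $\frac14$ to the last sum in (\ref{eq:boundary}). At most $8m$ vertices outside $X$ are ambiguous. Hence there are at most $16m$ ambiguous vertices.

Let $T$ contain each vertex of $X$ independently with probability $q=4000\rho\ell<1$. Let
$$\hat X=\{v\in V(\Gamma):w(v,T)\ge q/2\},$$
and let $D$ be the symmetric difference of $X$ and $\hat X$. The variable $w(v,T)/q$ is a sum of independent terms in $[0,\frac1{4000\ell}]$, and its mean is $w(v,X)\le2$. By Lemma~\ref{lem:bernstein} with $\theta=\frac1{20}$ and $t=3\ell$, a vertex that is not ambiguous belongs to $D$ with probability at most $2d^{-3}$. Moreover, $D\subseteq N_\Gamma[X]$ and $|N_\Gamma[X]|\le12md^2$. Therefore $\ex{|T|+|D|}=O(m\ell)$. Fix $T$ with $|T|+|D|=O(m\ell)$.

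The pair $(T,D)$ determines $X$. Let $U=T\cup D\cup\{P\}$. Every vertex of $X$ belongs to $D$ or has a neighbor in $T$, and $U\subseteq N_\Gamma[X]$. Since $\Gamma[X]$ is connected, $U$ is connected in the third power of $\Gamma$, whose maximum degree is at most $d^4$. So $U$ is the vertex set of a walk of length $O(m\ell)$ from $P$ in this power. There are $e^{O(m\ell^2)}$ such walks, and at most $4^{|U|}$ choices of $(T,D)$ for each of them.
\end{proof}

For an obstacle $X$, let $x_X=\exp(-\ell^3m(X)/8)$. Since $m(X)\ge1$, Claim~\ref{cl:count} shows that every list $P$ satisfies
$$\sum_{X\ni P}x_X\le\sum_{j\ge1}\exp\bigl(O(j\ell^2)-j\ell^3/8\bigr)\le d^{-5}.$$

Let $F$ be obtained from $H$ by deleting all edges inside the blocks. Choose $I$ from the hard-core model on $F$ with fugacities $\ell^3w_c$. These fugacities satisfy the assumptions of Lemma~\ref{lem:hardcore}. For an obstacle $X$, let $A_X$ be the event that $I\cap O(X)=\emptyset$. Let $\EE_{A_X}$ consist of the events $A_Y$ such that $O(Y)$ intersects $N_F[O(X)]$. The set $N_F[O(X)]$ has at most $|X|\cdot 2d(d+1)\le m(X)d^4$ colors, and each such $Y$ contains the list of one of them. Hence the product of $1-x_Y$ over these $Y$ is at least $e^{-2m(X)/d}$.

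All events outside $\EE_{A_X}$ are determined by $I\setminus N_F[O(X)]$. By Lemma~\ref{lem:hardcore}(a), the probability of $A_X$ given that any prescribed set of them is avoided is at most
$$\exp(-\ell^3m(X)/4)\le x_Xe^{-2m(X)/d}.$$
By Theorem~\ref{thm:lll}, we can fix $I$ that intersects $O(X)$ for every obstacle $X$.

Let $\Gamma_I$ be the spanning subgraph of $\Gamma$ with the edges $PK$ such that $P\cap K\cap I\ne\emptyset$. Suppose that some set of lists violates Hall's condition in $\Gamma_I$. A minimal such set, together with its neighbors in $\Gamma_I$, forms an obstacle $X$ with $I\cap O(X)=\emptyset$, which is a contradiction. So $\Gamma_I$ has a matching covering all lists. This gives a color of $I$ in each list, with no two in the same block. Since $I$ is independent in $F$, these colors are independent in $H$.
\end{proof}

Taking $\rho$ and all weights equal to $\frac1{d+1}$ answers Question~\ref{q:const} in a special case.

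\begin{corollary}\label{cor:cliques}
Let $d$ be sufficiently large, and let $H$ be a cover of maximum degree at most $d$ with lists of size $d+2$. If $V(H)$ can be partitioned into cliques so that each color has at most $d/(\log d)^4$ neighbors outside its clique, then $H$ has an independent transversal.
\end{corollary}

\section{Sparse-dense decomposition}\label{sec:decomp}

For the rest of the paper, let $H$ be a cover as in Theorem~\ref{thm:main}. By Theorem~\ref{thm:haxell}, we can assume that $\mu<d\ell^{-300}$. We delete colors so that every list has size exactly $k=d+\lceil\mu\ell^{260}\rceil$. Let
$$\sigma=\frac{k-d}d\qquad\text{and}\qquad\eps=\ell^{-5}.$$
Thus $\mu\ell^{260}/d\le\sigma\le2\ell^{-40}$. The following lemma is a variant of the decomposition of Reed~\cite{Ree98}.

\begin{lemma}\label{lem:decomp}
There exist pairwise disjoint sets of colors, called blocks, such that every block $K$ has the following properties.
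\begin{itemize}
\item[(a)] We have $\bigl||K|-d\bigr|\le2\eps^4d$, and at most $2\eps^4d^2$ edges leave $K$.
\item[(b)] Each color of $K$ has at most $2\eps d$ neighbors outside $K$ and at most $2\eps d$ non-neighbors in $K$.
\item[(c)] Each color outside $K$ has at least $\eps d/2$ non-neighbors in $K$.
\item[(d)] Each list has at most $2\mu$ colors in $K$.
\end{itemize}
Moreover, if a color belongs to no block, then its neighborhood spans fewer than $(1-\eps^5)d^2/2$ edges.
\end{lemma}
\begin{proof}
Call a color $v$ \emph{central} if $N(v)$ spans at least $(1-\eps^5)d^2/2$ edges. In that case $|N(v)|\ge(1-\eps^5)d$ and
$$\sum_{u\in N(v)}\bigl(d-|N(u)\cap N(v)|\bigr)\le\eps^5d^2.$$
In particular, at most $\eps^5d^2$ edges leave $N(v)$. Also, $N(v)$ spans at most $\eps^5d^2/2$ non-edges. Let $K_v$ be the set of colors with at least $(1-\eps)d$ neighbors in $N(v)$. Then $v\in K_v$, and the bounds above give
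$$|N(v)\setminus K_v|\le\eps^4d\qquad\text{and}\qquad|K_v\setminus N(v)|\le2\eps^5d.$$
An edge leaving $K_v$ either leaves $N(v)$ or has an end in one of these two sets, and so (a) holds for $K_v$. A color of $K_v$ has at least $(1-\eps-\eps^4)d$ neighbors in $K_v$, and any other color has at most $(1-\eps+2\eps^5)d$. This gives (b) and (c). For a list $P$, the number of edges between $P\cap K_v$ and $K_v\setminus P$ is at least $(1-2\eps)d|P\cap K_v|$ and at most $\mu|K_v|$. This gives (d).

Let the blocks be a maximal family of pairwise disjoint sets $K_v$. Consider a central color $u$. The set $K_u$ intersects some block $K_v$, and so $|N(u)\cap N(v)|\ge(1-2\eps)d$. A pair with one color in $N(u)\cap N(v)$ and the other in $N(u)\setminus N(v)$ is an edge leaving $N(v)$ or a non-edge in $N(u)$. Hence $|N(u)\setminus N(v)|\le2\eps^5d$. It follows that $|N(u)\cap N(v)|\ge(1-3\eps^5)d$, and so $u\in K_v$.
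\end{proof}

Fix such blocks. The colors in the blocks are \emph{dense}, and the other colors are \emph{sparse}. For a dense color $c$, let $e_c=|N^+(c)|$. For a block $K$, let $e_K$ be the average of $e_c$ over $c\in K$. By Lemma~\ref{lem:decomp}, we have $e_c\le2\eps d$ and $e_K\le3\eps^4d$.

In each block $K$, fix a maximal family of disjoint \emph{couples}, where a couple consists of two non-adjacent colors of $K$ from different lists. Let $b_K$ be the number of these couples. Their colors are called \emph{coupled}. A non-edge in $K$ lies within a list or contains a coupled color, and so $K$ spans at most $\mu|K|+4\eps db_K$ non-edges. Since the average degree of the colors of $K$ is at most $d$, we obtain
\begin{equation}\label{eq:size}
|K|\le d+3\mu+9\eps b_K-e_K.
\end{equation}

\section{Probabilistic analysis}\label{sec:prob}

We use the parameters
$$\kappa=\ell^{-26},\qquad\eta=\ell^{-36},\qquad R=\lceil\ell^{63}\rceil,\qquad s_0=\mu\ell^{220}.$$
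Note that $s_0/d=o(\eta\sigma)$. Some lists will receive sparse colors in a procedure with $R$ rounds, and a list treated in round $j$ will sample $m_j$ colors, where
$$p_j=1-\Bigl(1-\frac\kappa2\Bigr)\frac jR\quad(0\le j\le R),\qquad m_j=\Bigl\lceil\frac{\log(1/\eta)}{p_{j-1}}\Bigr\rceil\quad(1\le j\le R).$$
We have $p_j\ge\kappa/2$ and $m_j\le\ell^{27}$. The average of the numbers $m_j$ is much smaller, as comparison with an integral gives
\begin{equation}\label{eq:avg}
\frac1R\sum_{j=1}^Rm_j\le1+2\log(1/\eta)\log(2/\kappa)=o(\ell).
\end{equation}

We first describe the input of this procedure. It consists of
\begin{itemize}
\item an independent set $I_0$ with at most one color in each list,
\item a division of the lists disjoint from $I_0$ into \emph{open} and \emph{scheduled} ones,
\item for each scheduled list $Q$, a round $j_Q\in[R]$ and a set $S_Q$ of sparse colors of $Q$, and
\item weights $w_c\ge0$ of the colors, which are zero except on dense colors of open lists.
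\end{itemize}
For a dense color $c$ in a block $K$, let
$$\lambda_c=\sum_{Q\text{ scheduled}}m_{j_Q}\frac{|N(c)\cap S_Q|}{|S_Q|},\qquad\lambda_K=\sum_{c'\in K}w_{c'}\lambda_{c'},$$
$$\alpha_c=\ell^{-2}\bigl(w(N^+(c))+\lambda_c\bigr)+\ell^6\lambda_K^2+\ell^{-50}\lambda_K.$$
Thus $\lambda_c$ will be the expected number of samples adjacent to $c$, and $\alpha_c$ is the fraction of the weight of $c$ that we are prepared to lose. These data form a \emph{setting} if the following conditions hold.
\begin{itemize}
\item[(i)] No color of positive weight and no color of a set $S_Q$ has a neighbor in $I_0$. Each set $S_Q$ has size at least $s_0/2$.
\item[(ii)] For every color $y$ and every $j\in[R]$, the sum of $|N(y)\cap S_Q|/|S_Q|$ over the scheduled lists $Q$ with $j_Q=j$ is at most $(1-\kappa)/R$.
\item[(iii)] Every dense color $c$ satisfies $w_c\le\frac1{\eta d}$, $w(N^+(c))\le5\eps$, and $\lambda_c\le\frac1{10}$.
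\item[(iv)] Every block $K$ satisfies $w(K)\le1$, $\lambda_K\le\ell^{-18}$, and $w(N(y)\cap K)\le1-\eps/3$ for every sparse color $y$.
\item[(v)] Every open list $P$ satisfies $\sum_cw_c(1-\alpha_c)\ge1+\sigma/4$, where the sum is over the dense colors of $P$.
\end{itemize}

\subsection{Existence of a setting}

Let $\tau=\frac1{100}$ and $\pi=\tau/k$. An \emph{item} is a single sparse color or one of the fixed couples. Let $\pi_i=\pi$ if the item $i$ is a sparse color, and $\pi_i=\pi/2$ if it is a couple. Two distinct items \emph{conflict} if a color of one is adjacent to, or in the same list as, a color of the other. Each item conflicts with at most $4k$ items.

We \emph{activate} each item $i$ independently with probability $2\pi_i$. Let $\beta_i\ge1-8\tau$ be the probability that no item conflicting with $i$ is active. Each item $i$ also flips an independent coin, which succeeds with probability $\frac1{2\beta_i}$. An item is \emph{retained} if it is active, its coin succeeds, and no conflicting item is active. This happens with probability exactly $\pi_i$.

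Let $I_0$ be the set of colors in the retained items. It is independent and has at most one color in each list. A color \emph{survives} if it has no neighbor in $I_0$.

\begin{lemma}\label{lem:survive}
Each sparse color $y$ survives with probability at least $1-\tau+3\kappa$.
\end{lemma}
\begin{proof}
Let $S$ be the set of sparse neighbors of $y$, and let $X$ be the number of retained items containing a neighbor of $y$. Since $\kappa=o(\eps^5)$, it suffices to show that $\Pr{X\ge1}\le\tau-\Omega(\eps^5)$. We have $\ex X\le\tau-\frac\pi2(d-|S|)$, and so we are done if $|S|\le(1-\eps^5/4)d$.

Otherwise, by Lemma~\ref{lem:decomp}, the number of non-conflicting pairs in $S$ is at least
$$\binom{|S|}2-\frac{(1-\eps^5)d^2}2-\mu d\ge\frac{\eps^5d^2}5.$$
For such a pair, consider the event that both colors are active, both coins succeed, and no other item that conflicts with one of them or contains a neighbor of $y$ is active. Its probability is at least $\pi^2(1-9k\cdot2\pi)\ge\pi^2/2$. These events are disjoint, and each implies $X=2$. Hence $\Pr{X\ge1}\le\ex X-\Pr{X\ge2}\le\tau-\pi^2\eps^5d^2/10$, as required.
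\end{proof}

In this subsection, an event is \emph{likely} if it fails with probability $O(e^{-\ell^2})$.

\begin{lemma}\label{lem:conc}
In each of the following cases, it is likely that $|X-\ex X|\le\eta^3M+\ell^{125}\omega$.
\begin{itemize}
\item[(a)] The variable $X$ is a sum of independent variables in $[0,\omega]$, and $M=\ex X$.
\item[(b)] We have $X=\sum_ja_j\ind{T_j\text{ contains a retained item}}$ for some sets $T_j$ of items and some $a_j\ge0$. The numbers $a(i)=\sum_{j:i\in T_j}a_j$ are at most $\omega$, at most $d^3$ of them are non-zero, and $M=\pi\sum_ia(i)$.
\end{itemize}
\end{lemma}
\begin{proof}
Case (a) follows from Lemma~\ref{lem:bernstein}. For (b), we can assume that $\omega=1$. We apply Theorem~\ref{thm:moment}, where $Z_i$ records the activation and the coin of the item $i$. Replacing $Z_i$ has no effect unless $i$ is active before or after the replacement. It can only affect the retention of $i$ and of the active items conflicting with $i$. Let $D_i$ be the sum of $a(\cdot)$ over these items, including $i$. Then
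$$V\le\sum_i\bigl(\ind{i\text{ is active}}+2\pi\bigr)D_i^2.$$
Call an item \emph{relevant} if it is, or conflicts with, an item $i$ with $a(i)>0$. There are at most $d^5$ relevant items, and $D_i=0$ for the others. In particular, $V\le d^8$ always holds.

Let $W$ be the sum of $a(i)$ over the active items. By Lemma~\ref{lem:upper}, with probability at least $1-e^{-\ell^4/2}$ we have $W\le4M+\ell^4$ and every relevant item conflicts with at most $\ell^4$ active items. In that case $D_i\le\ell^4+1$ for all $i$, and exchanging the order of summation gives
$$\sum_i\bigl(\ind{i\text{ is active}}+2\pi\bigr)D_i\le W+2M+W(\ell^4+1).$$
Thus $V=O(\ell^{12}(M+1))$ in this case. For $q=\ell^2$, it follows that $\|V\|_{q/2}\le O(\ell^{12}(M+1))+d^8e^{-\ell^2}$, and so $\|X-\ex X\|_q=O(\ell^7\sqrt{M+1})$. By Markov's inequality, with probability at least $1-e^{-q}$,
\[|X-\ex X|\le O\bigl(\ell^7\sqrt{M+1}\bigr)\le\eta^3(M+1)+O(\ell^{14}\eta^{-3})\le\eta^3M+\ell^{125}.\qedhere\]
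\end{proof}

Next, we choose the scheduled lists. Suppose that a list $P$ has $s_P$ sparse colors and $r_P$ coupled colors. Then $P$ intersects $I_0$ with probability exactly $\gamma_P=\pi(s_P+r_P/2)\le\tau$. Let
$$z_P=\begin{cases}0&\text{if }s_P<s_0,\\[2pt]1&\text{if }s_P\ge(1-4\eta)k,\\[2pt]\dfrac{(1-\tau)(1+\eta)s_P}{(1-\gamma_P)k}&\text{otherwise,}\end{cases}$$
and let $o_P=(1-\gamma_P)(1-z_P)$. In the third case,
\begin{equation}\label{eq:open}
ko_P=k-s_P-\tfrac\tau2r_P-(1-\tau)\eta s_P\ge2\eta k.
\end{equation}
Hence $z_P\in[0,1]$, and $o_P\ge2\eta$ whenever $z_P<1$. In all three cases,
\begin{equation}\label{eq:z}
z_P\le2s_P/k\qquad\text{and}\qquad(1-\gamma_P)z_P\le(1-\tau)(1+5\eta)s_P/k.
\end{equation}
Independently of everything else, each list $P$ receives a \emph{label} $j_P$. The label is $0$ with probability $1-z_P$, and it equals each $j\in[R]$ with probability $z_P/R$. A list disjoint from $I_0$ is open if its label is $0$, and scheduled otherwise. So $P$ is open with probability $o_P$. For a scheduled list $Q$, let $S_Q$ be the set of its surviving sparse colors.

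\begin{lemma}\label{lem:labels}
Let $a_P\in[0,\omega]$ be given for each list $P$, with at most $2d$ of these numbers non-zero. Let $Y$ be the sum of $a_P$ over the lists that have label $j$ and are disjoint from $I_0$. It is likely that
$$Y\le\ex Y+4\ell^{125}\omega+\begin{cases}2\eta^3\ex Y&\text{if }j\ne0,\\3\eta^3\sum_Pa_P(s_P+r_P)/k&\text{if }j=0.\end{cases}$$
\end{lemma}
\begin{proof}
The expectation of $Y$ given the labels is $Y_0=\sum_Pa_P(1-\gamma_P)\ind{j_P=j}$. If $j\ne0$, we apply Lemma~\ref{lem:conc}(a) to $Y_0$. If $j=0$, we apply it to $\sum_Pa_P(1-\gamma_P)\ind{j_P\ne0}$, which is a constant minus $Y_0$ and has mean at most $2\sum_Pa_Ps_P/k$ by (\ref{eq:z}).

Now fix the labels. Then $Y$ is a constant minus $\sum_{P:j_P=j}a_P\ind{P\cap I_0\ne\emptyset}$. Lemma~\ref{lem:conc}(b) applies to this sum with $2\omega$ in place of $\omega$ and with $M=\tau\sum_{P:j_P=j}a_P(s_P+r_P)/k\le Y_0/2$. Adding the two deviations gives the claim.
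\end{proof}

It remains to define the weights. For a dense color $c$ in a block $K$, let $q_c$ be the probability that $c$ survives, and let
$$h_c=\frac{\tau(e_c+e_K+b_K)}{40d},\qquad u_c=\frac{(1+\sigma/2+h_c)\bigl(1-0.4\tau\ind{c\text{ is coupled}}\bigr)}{kq_c}.$$
For a list $P$, let $g_P=\eta(s_P+r_P)/(2k)$. If $c$ is a surviving dense color of an open list $P$, we set
$$w_c=(1-g_P)u_c/o_P.$$
All other colors have weight zero. The terms $h_c$ and $g_P$ will absorb the random fluctuations of the weights of the lists and of the blocks, respectively.

\begin{lemma}\label{lem:u}
Every dense color $c$ satisfies $0.9/d\le u_c\le2/k$, and every block $K$ satisfies $u(K)\le1-\sigma/3$.
\end{lemma}
\begin{proof}
For $c\in K$, we have $1-q_c\le\pi(e_c+b_K/2)\le\tau$ and $h_c\le\tau$. This gives the first claim, and also
$$ku_c\le1+\sigma/2+h_c+1.1\pi(e_c+b_K/2)-0.4\tau\ind{c\text{ is coupled}}.$$
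Summing over $K$, and using $|K|\le1.01d$ and (\ref{eq:size}), we get
\[ku(K)\le|K|+0.51\sigma d+1.3\tau e_K-0.1\tau b_K\le d+3\mu+0.51\sigma d\le k(1-\sigma/3).\qedhere\]
\end{proof}

\begin{lemma}\label{lem:setting}
There exists a setting.
\end{lemma}
\begin{proof}
Let $Q^s$ denote the set of sparse colors of a list $Q$. For a dense color $c$ and a block $K$, let
$$\lambda_c^*=\sum_{Q:j_Q\ne0}2m_{j_Q}\frac{|N(c)\cap Q^s|}{s_Q}\qquad\text{and}\qquad\lambda_K^*=\frac1d\sum_{c\in K}\lambda_c^*.$$
These variables depend only on the labels. By (\ref{eq:avg}) and (\ref{eq:z}), we have $\ex{\lambda_c^*}\le\ell e_c/(4d)$. We now give five families of likely events.

\smallskip\noindent(A) \emph{If $s_Q\ge s_0$, then at least $(1-\tau+2\kappa)s_Q$ colors of $Q^s$ survive.}

Apply Lemma~\ref{lem:conc}(b) to the number of colors of $Q^s$ that do not survive, with $\omega=2\mu$ and $M\le s_Q$. The deviation is at most $\kappa s_Q$, and Lemma~\ref{lem:survive} bounds the mean.

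\smallskip\noindent(B) \emph{For a color $y$ and $j\in[R]$, the sum of $\frac{|N(y)\cap Q^s|}{(1-\tau+2\kappa)s_Q}$ over the scheduled lists $Q$ with label $j$ is at most $(1-\kappa)/R$.}

By (\ref{eq:z}), the mean is at most $\frac{(1-\tau)(1+5\eta)}{(1-\tau+2\kappa)R}\le(1-1.5\kappa)/R$. Lists with $s_Q<s_0$ are never scheduled, and so Lemma~\ref{lem:labels} applies with $\omega=2\ell^{-220}$. The deviation is at most $2\eta^3/R+8\ell^{-95}\le\kappa/(2R)$.

\smallskip\noindent(C) \emph{We have $\sum_cw_cf(c)\le\sum_cu_cf(c)+\mu\ell^{165}/d$ for each of the following functions $f$ on the dense colors: the indicator of a block $K$, of a non-empty set $N(y)\cap K$ with $y$ sparse, or of a set $N^+(c')$; and the function equal to $e_c/d$ on a block and to zero elsewhere.}

Each such $f$ takes values in $[0,1]$, and its support has at most $2d$ colors, at most $2\mu$ of them in each list. For a list $P$ with $z_P<1$, let $U_P=\sum_{c\in P}u_cf(c)$ and $a_P=(1-g_P)U_P/o_P\le\frac{2\mu}{\eta d}$. For the other lists, let $U_P=a_P=0$. The left side is at most the sum of $a_P$ over the open lists, whose mean is $\sum_P(1-g_P)U_P$. Since $o_P\ge2\eta$, the deviation in Lemma~\ref{lem:labels} is at most $3\eta\sum_Pg_PU_P+8\mu\ell^{161}/d$.

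\smallskip\noindent(D) \emph{Each dense color $c$ satisfies $\lambda_c^*\le\ell e_c/(2d)+\ell^{-60}$.}

This follows from Lemma~\ref{lem:conc}(a), as each list contributes at most $2\mu\ell^{27}/s_0\le\ell^{-192}$.

\smallskip\noindent(E) \emph{For a list $P$ with $z_P<1$, let $G_P=\frac1k\sum_ch_c$, where all sums over $c$ range over the dense colors of $P$. Then}
\begin{align}
\sum_c(1-g_P)u_c\ind{c\text{ survives}}&\ge(1+\sigma/2)o_P+G_P/3-4s_0/d,\label{eq:mass}\\
\frac1k\sum_c\bigl(\lambda_c^*+\lambda_{K(c)}^*\bigr)&\le10^4\ell G_P+s_0/d.\label{eq:risk}
\end{align}

To see this, note first that
$$\sum_c(1-g_P)\bigl(1-0.4\tau\ind{c\text{ is coupled}}\bigr)\ge k-s_P-0.4\tau r_P-\tfrac\eta2(s_P+r_P)\ge ko_P-2s_0.$$
The last inequality follows from (\ref{eq:open}) if $s_P\ge s_0$, and from $ko_P\le k-\tau r_P/2$ if $s_P<s_0$. So the left side of (\ref{eq:mass}) has mean at least $(1+\sigma/2)o_P+G_P/2-3s_0/d$. Apply Lemma~\ref{lem:conc}(b) to the corresponding sum over the colors that do not survive. We can take $\omega=4\mu/k$, and $M\le\frac2k\sum_c\pi(e_c+b_{K(c)})\le80G_P$. This gives (\ref{eq:mass}).

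The left side of (\ref{eq:risk}) is a sum of independent contributions of the lists, and its mean is at most $2000\ell G_P$. Every sparse color $y$ satisfies $\sum_c\bigl(\ind{c\in N(y)}+|N(y)\cap K(c)|/d\bigr)\le3\mu$, by Lemma~\ref{lem:decomp}(d). Hence each contribution is at most $6\mu\ell^{27}/k$, and (\ref{eq:risk}) follows from Lemma~\ref{lem:conc}(a).

\smallskip
Consider the graph on the colors in which two colors are joined if they are adjacent or share a list. It has maximum degree at most $3d$, and two colors of a block are at distance at most two in it. We can assign each of the events (A)--(E) to a color so that the event depends only on random choices within a bounded distance of this color, and each color gets at most $d^2$ events. Thus each event is mutually independent of all but $d^{O(1)}$ others. By Theorem~\ref{thm:lll}, we can fix an outcome in which all of them hold.

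We check that this outcome is a setting. Conditions (i) and (ii) follow from (A) and (B), and (A) also gives $\lambda_c\le\lambda_c^*$. We have $w_c\le\frac1{\eta d}$ since $o_P\ge2\eta$. By (C) and Lemma~\ref{lem:u},
$$w(K)\le1\qquad\text{and}\qquad w(N^+(c))\le2e_c/d+s_0/d\le5\eps.$$
For a sparse color $y$, Lemma~\ref{lem:decomp}(c) gives $u(N(y)\cap K)\le u(K)-0.45\eps$, and so $w(N(y)\cap K)\le1-\eps/3$. By (D), we have $\lambda_c\le\frac1{10}$. By (D) and the last function in (C),
\begin{equation}\label{eq:lambdaK}
\lambda_K\le2\ell e_K/d+2\ell^{-60}\le\ell^{-18}.
\end{equation}
This proves (iii) and (iv).

For (v), we bound $\alpha_c$. If $\lambda_K\ge4\ell^{-60}$, then (\ref{eq:lambdaK}) gives $\lambda_K\le4\ell e_K/d$, and so $\ell^6\lambda_K^2\le\ell^{-2}e_K/d$. Otherwise $\ell^6\lambda_K^2\le\ell^{-50}\lambda_K$. Moreover, $\lambda_K\le\ell^{36}\lambda_K^*$ by (iii). Therefore, for $c\in K$,
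$$\alpha_c\le\ell^{-2}\Bigl(\frac{2e_c+e_K}d+\lambda_c^*+\lambda_K^*\Bigr)+\frac{s_0}d.$$
Let $P$ be an open list. By (\ref{eq:risk}), the sum of $u_c\alpha_c$ over its dense colors is $O(G_P/\ell+s_0/d)$. Together with (\ref{eq:mass}), this gives
$$o_P\sum_cw_c(1-\alpha_c)\ge(1+\sigma/2)o_P-O(s_0/d).$$
Since $o_P\ge2\eta$ and $s_0/d=o(\eta\sigma)$, condition (v) follows.
\end{proof}

\subsection{Reweighting the blocks}

From now on, we fix a setting. Each scheduled list $Q$ draws a sequence of $m_{j_Q}$ \emph{samples} uniformly from $S_Q$, with all samples independent. We will not use any dense color adjacent to a sample. Simply discarding the weight of these colors would cost too much, and so we redistribute it.

For a block $K$, let $D_K$ be the sum of $w(N(y)\cap K)$ over all samples $y$, counted with multiplicity. Then $\ex{D_K}=\lambda_K$.

\begin{lemma}\label{lem:reweight}
For every block $K$, there exist weights $w'_c\ge0$ for $c\in K$, determined by the set of colors of $K$ adjacent to a sample, with the following properties.
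\begin{itemize}
\item[(a)] We have $w'(K)\le1$, and $w'_c=0$ if $c$ is adjacent to a sample.
\item[(b)] We have $w'_c\le7w_c/\eps$ and $w'_c\le(2+6D_K/\eps)w_c$.
\item[(c)] We have $\ex{w'_c}\ge(1-\ell^6\lambda_K^2)w_c$.
\item[(d)] Changing one sample from $y$ to $y'$ changes $w'_c$ by at most $\omega_c(y)+\omega_c(y')$, where
$$\omega_c(y)=40\eps^{-2}w_c\bigl(\ind{c\in N(y)}+w(N(y)\cap K)\bigr).$$
\end{itemize}
\end{lemma}
\begin{proof}
Add to $K$ an auxiliary element of weight $1-w(K)$ with no neighbors, so that the total weight is one. Let $A$ be the set of elements adjacent to no sample, and let $f=1/\max(w(A),\eps/6)$. Since $1-w(A)\le D_K$, we have
$$1\le f\le\min(6/\eps,\,1+6D_K/\eps).$$
Let $a_c=\ex{f\cdot\ind{c\in A}}$. By (iii), each element belongs to $A$ with probability at least $0.9$. Together with (iv), this gives $0.9\le a_c\le1.1$. Let $w'_c=0$ for $c\notin A$, and for $c\in A$ let
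$$w'_c=w_c\Bigl(f+\sum_{c'\in A}\frac{w_{c'}(a_{c'}-a_c)}{\Pr{c,c'\in A}}\Bigr).$$
The term of $c'$ in the sum has absolute value at most $w_{c'}/4$. So the new weights are non-negative and satisfy (b). The contributions of these sums to $w'(A)$ cancel in pairs, and so $w'(A)=fw(A)\le1$. This gives (a).

For (d), note that $A$ can only change within $N(y)\cup N(y')$. If $c$ belongs to this set, we use (b). Otherwise, we use the bound on the terms of the sum and the fact that $f$ is a $36\eps^{-2}$-Lipschitz function of $w(A)$.

For (c), we have
$$\ex{w'_c}=w_c\Bigl(a_c+\sum_{c'}w_{c'}(a_{c'}-a_c)\Bigr)=w_c\ex{fw(A)}\ge w_c\Pr{w(A)\ge\eps/6}.$$
Write $D_K=\sum_i\theta_i$, where $\theta_i$ is the contribution of the $i$-th sample. By (iv), we have $\theta_i\le1-\eps/3$. If $w(A)<\eps/6$, then $D_K>1-\eps/6$, and so
$$\sum_{i\ne j}\theta_i\theta_j=\sum_i\theta_i(D_K-\theta_i)\ge\eps/12.$$
By independence, the left side has mean at most $\lambda_K^2$. Hence $\Pr{w(A)<\eps/6}\le12\lambda_K^2/\eps\le\ell^6\lambda_K^2$.
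\end{proof}

\subsection{Coloring the scheduled lists}

We use the samples to color most of the scheduled lists. Fix an ordering of the lists and an ordering of the colors. For every scheduled list $Q$, we construct sets
$$S_Q=L_0(Q)\supseteq L_1(Q)\supseteq\cdots\supseteq L_R(Q)\qquad\text{with}\qquad|L_j(Q)|=\lceil p_j|S_Q|\rceil.$$
For $j=1,\ldots,R$, round $j$ proceeds as follows.
\begin{itemize}
\item Each scheduled list $Q$ with $j_Q=j$ \emph{proposes} its first sample that belongs to $L_{j-1}(Q)$, if there is one. The proposal is \emph{accepted} unless it is adjacent to a proposal of an earlier list in the same round.
\item For each scheduled list $Q$, let $L_j(Q)$ consist of the first $\lceil p_j|S_Q|\rceil$ colors of $L_{j-1}(Q)$ that are adjacent to no proposal of round $j$. If there are too few such colors, we say that $Q$ \emph{overflows}, and we take the first $\lceil p_j|S_Q|\rceil$ colors of $L_{j-1}(Q)$ instead.
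\end{itemize}
Let $I_1$ be the set of accepted proposals. A scheduled list disjoint from $I_1$ is \emph{left over}. If no list overflows, then $I_0\cup I_1$ is independent and has no neighbor in any set $L_R(Q)$.

For a dense color $c$, let $\psi_c=\sum_{c'}w_{c'}D_{K(c')}$, where the sum is over the dense colors $c'\in N^+(c)$. Extend $w'$ by zero to the sparse colors. By (iii) and Lemma~\ref{lem:reweight}(b),
\begin{equation}\label{eq:psi}
w'(N^+(c))\le10\eps+6\psi_c/\eps.
\end{equation}
From now on, sums over $c\in P$ range over the dense colors of $P$.

\begin{lemma}\label{lem:rounds}
The samples can be chosen so that no list overflows and the following inequalities hold for every color $y$ and every open list $P$:
\begin{align}
\sum_{Q\text{ left over}}\frac{|N(y)\cap S_Q|}{|S_Q|}&\le5\eta,\label{eq:left1}\\
\sum_{Q\text{ left over}}\ \sum_{x\in S_Q}\frac{w(N(x)\cap P)}{|S_Q|}&\le4\eta\sum_{c\in P}w_c\lambda_c+\mu\ell^{101}/d,\label{eq:left2}\\
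\sum_{c\in P}w_c\psi_c&\le2\ell^{-18}\sum_{c\in P}w_cw(N^+(c))+\mu\ell^{137}/d,\label{eq:psisum}\\
w'(P)&\ge\sum_{c\in P}w_c\Bigl(1-\ell^6\lambda_{K(c)}^2-\ell^{-60}\bigl(\lambda_c+\lambda_{K(c)}\bigr)\Bigr)-s_0/d.\label{eq:newmass}
\end{align}
\end{lemma}
\begin{proof}
Let $t=\ell^{65}$. We define bad events of probability at most $2e^{-t}$ each.

The first bad events are that a given list $Q$ overflows in a given round $j$. Condition on the samples of the earlier rounds. The proposals of round $j$ are then independent, and a list $Q'$ proposes a given color with probability at most $1/(p_{j-1}|S_{Q'}|)$. The number of edges between these proposals and $L_{j-1}(Q)$ is a sum of independent variables in $[0,\mu]$. By (ii), its mean is at most
$$|L_{j-1}(Q)|\cdot\frac{1-\kappa}{Rp_{j-1}}\le(1-\kappa)\frac{|S_Q|}R+1.$$
An overflow requires more than $|L_{j-1}(Q)|-|L_j(Q)|\ge(1-\kappa/2)|S_Q|/R-1$ such edges. We have $\kappa|S_Q|/R=\Omega(\mu\ell^{131})$, while $\mu t/\kappa=\mu\ell^{91}$. So Lemma~\ref{lem:bernstein} with $\theta=\kappa/4$ gives the required bound.

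Call a list $Q$ of round $j$ \emph{unlucky} if it is left over and at most $2|S_Q|/R$ colors of $L_{j-1}(Q)$ are adjacent to proposals of earlier lists in round $j$. If no list overflows, then every list that is left over is unlucky. Reveal the samples list by list, ordered by rounds and within each round by the fixed ordering. The proposal of $Q$, if it exists, is uniform in $L_{j-1}(Q)$. So the conditional probability that $Q$ is unlucky is at most
$$(1-p_{j-1})^{m_j}+\frac2{Rp_{j-1}}\le2\eta.$$
By Lemma~\ref{lem:upper}, for any numbers $a_Q\in[0,\omega]$, the event that
$$\sum_{Q\text{ unlucky}}a_Q>4\eta\sum_Qa_Q+\omega t$$
has probability at most $e^{-t}$. We declare this event bad when the numbers $a_Q$ are the terms of (\ref{eq:left1}) or of (\ref{eq:left2}). In the first case, $\omega=2\ell^{-220}$ and $\sum_Qa_Q\le1$ by (ii). In the second case, $\omega=\frac\mu{\eta d}$ and $\sum_Qa_Q\le\sum_{c\in P}w_c\lambda_c$. Avoiding these events and the overflows thus gives (\ref{eq:left1}) and (\ref{eq:left2}).

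The remaining bad events are the failures of (\ref{eq:psisum}) and (\ref{eq:newmass}). The left side of (\ref{eq:psisum}) is a sum of independent contributions of the samples. By (iv), its mean is at most $\ell^{-18}\sum_{c\in P}w_cw(N^+(c))$. A sample $x$ contributes at most
$$\sum_Kw(N(x)\cap K)\sum_{c'\in K}w_{c'}w(N(c')\cap P)\le w(N(x))\cdot\frac\mu{\eta d}\le\frac\mu{\eta^2d}.$$
So Lemma~\ref{lem:upper} gives the required bound.

For (\ref{eq:newmass}), we apply Lemma~\ref{lem:bernstein} to $w'(P)$, whose mean is bounded by Lemma~\ref{lem:reweight}(c). By Lemma~\ref{lem:reweight}(d), we can use the function $x\mapsto\sum_{c\in P}\omega_c(x)$ for every sample. Since $w(P\cap K)\le\frac{2\mu}{\eta d}$ for each block $K$, this function is at most $\omega=120\eps^{-2}\mu/(\eta^2d)$. We can take $M=40\eps^{-2}\sum_{c\in P}w_c(\lambda_c+\lambda_{K(c)})$. For $\theta=\eta^2$, the deviation is at most
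$$40\ell^{-62}\sum_{c\in P}w_c\bigl(\lambda_c+\lambda_{K(c)}\bigr)+O(\mu\ell^{219}/d),$$
as needed.

Join two lists if an edge of $H$ runs between them. The resulting graph has maximum degree at most $kd$. The set $L_j(Q)$ is determined by the samples of the lists within distance $j$ of $Q$. Each bad event belongs to a list and is determined by the samples within distance $R+O(1)$ of it, and each list has $O(d)$ bad events. Hence each bad event is mutually independent of all but $d^{O(R)}=e^{O(\ell^{64})}$ others. Since $t=\ell^{65}$, the lemma follows from Theorem~\ref{thm:lll}.
\end{proof}

\subsection{Completing the transversal}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a setting by Lemma~\ref{lem:setting} and samples by Lemma~\ref{lem:rounds}. We first color the lists that are left over. Let $F$ be the subgraph of $H$ induced by the sets $L_R(Q)$ of these lists. Choose $I$ from the hard-core model on $F$, where $x\in L_R(Q)$ has fugacity
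$$\varphi_x=\frac{\ell^2}{|L_R(Q)|}\le\frac{2\ell^{28}}{|S_Q|}\le1.$$
By (\ref{eq:left1}), the neighbors of a vertex of $F$ have total fugacity at most $10\ell^{-8}$. So Lemma~\ref{lem:hardcore} applies. We consider two kinds of bad events.
\begin{itemize}
\item For a list $Q$ that is left over, the event that $I\cap L_R(Q)=\emptyset$.
\item For an open list $P$, the event that
$$\sum_{x\in I}w(N(x)\cap P)>2\sum_{x\in V(F)}\varphi_xw(N(x)\cap P)+\frac{\mu\ell^2}{\eta d}.$$
\end{itemize}
Each event is determined by $I\cap O$, where $O$ is $L_R(Q)$ or the set of vertices of $F$ with a neighbor in $P$, respectively. By Lemma~\ref{lem:hardcore}, it has probability at most $e^{-\ell^2/4}$ given any event determined by $I\setminus N_F[O]$. All but $d^{O(1)}$ bad events are determined by $I\setminus N_F[O]$. By Theorem~\ref{thm:lll}, we can fix $I$ avoiding all bad events.

Let $I_2$ consist of one color of $I$ from each list that is left over. Then $J=I_0\cup I_1\cup I_2$ is independent and has exactly one color in each list that is not open.

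For a dense color $c$, let $w''_c=0$ if $c$ has a neighbor in $I_2$ or $\psi_c>\eps^2$, and let $w''_c=w'_c$ otherwise. Every color of $I_1$ is a sample. So by (i) and Lemma~\ref{lem:reweight}(a), no color with $w''_c>0$ has a neighbor in $J$.

Let $P$ be an open list. By Lemma~\ref{lem:reweight}(b), the choice of $I$, (\ref{eq:left2}), and (\ref{eq:psisum}),
\begin{align*}
w'(P)-w''(P)&\le\frac7\eps\Bigl(\sum_{x\in I}w(N(x)\cap P)+\eps^{-2}\sum_{c\in P}w_c\psi_c\Bigr)\\
&\le O(\ell^{-3})\sum_{c\in P}w_c\bigl(\lambda_c+w(N^+(c))\bigr)+s_0/d.
\end{align*}
Combining this with (\ref{eq:newmass}), the definition of $\alpha_c$, and (v), we obtain
$$w''(P)\ge\sum_{c\in P}w_c(1-\alpha_c)-2s_0/d\ge1+\sigma/8.$$
Every block $K$ satisfies $w''(K)\le1$ and
$$w''(P\cap K)\le2\mu\cdot\frac7{\eps\eta d}\le\sigma/8.$$
Finally, if $w''_c>0$, then $\psi_c\le\eps^2$, and so (\ref{eq:psi}) gives $w''(N^+(c))\le16\eps\le\ell^{-4}$.

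Thus Theorem~\ref{thm:hall} applies with $\rho=\sigma/8$ to the cover induced by the colors with $w''_c>0$. It gives an independent set with one color in each open list and no neighbor in $J$. Its union with $J$ is an independent transversal of $H$.
\end{proof}

\end{document}
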